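\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\tp}[1]{\prescript{t}{}{#1}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{problem}{Critical Exponent Problem}
\theoremstyle{remark}
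\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Critical Exponents for Strong Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exact rate of exponential growth at which Lafforgue's strong property (T) for Hilbert space representations breaks down for $\SL_n(F)$ and its cocompact lattices, where $F$ is any local field. For $\SL_3(\R)$, the critical exponent is $3/4$; the known lower bound was $1/4$. For $\SL_n(\R)$ with $n \geq 8$, it is $n/2$. More generally, we characterise the growth rates that admit a Kazhdan projection, or that force affine actions to have fixed points, in terms of $n-1$ explicit polytopes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Kazhdan Projections for $\SL_n$}

A \emph{length function} on a locally compact group $\Gamma$ is a locally bounded subadditive function $\ell : \Gamma \to [0,\infty)$; we do not require it to be symmetric. Let $\Cl_\ell(\Gamma)$ be the completion of $C_c(\Gamma)$ for the norm
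\[\|f\|_\ell \coloneqq \sup_\pi \|\pi(f)\|,\]
where $\pi$ runs over the strongly continuous representations on Hilbert spaces that satisfy $\|\pi(g)\| \leq e^{\ell(g)}$. A \emph{Kazhdan projection} is an element $p \in \Cl_\ell(\Gamma)$ of total mass $1$ such that $gp = pg = p$ for all $g \in \Gamma$. It acts in each such representation as a projection onto the invariant vectors.

For $\ell = 0$, the existence of $p$ is Kazhdan's property (T). Lafforgue \cite{Laf08} discovered that in higher rank, $p$ continues to exist when a small amount of exponential growth is allowed. This \emph{strong property (T)} is an obstruction to his approach to the Baum--Connes conjecture \cite{Laf10} and an ingredient in the work of Brown, Fisher, and Hurtado on Zimmer's conjecture \cite{BFH22}.

The basic example is $\SL_n(F)$, with $F$ a local field and $n \geq 3$, and the length function
\[\ell_0(g) \coloneqq \max\{\log\|g\|, \log\|g^{-1}\|\}.\]
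Here the operator norm is taken with respect to the normalised absolute value of $F$, so that for $F = \CC$ it is the square of the usual one.

\begin{problem}
Determine the supremum $s_n(F)$ of those $s \geq 0$ for which $\Cl_{s\ell_0 + c}(\SL_n(F))$ has a Kazhdan projection for every $c \geq 0$.
\end{problem}

To our knowledge, no such exponent has been determined for a simple group of higher rank. Earlier work gives lower bounds:
\begin{itemize}[leftmargin=*]
\item Lafforgue \cite{Laf08} proved that $s_n(F) > 0$, by harmonic analysis on a maximal compact subgroup of $\SL_3(F)$.
\item His method gives $s_3(\R) \geq 1/4$; see de la Salle \cite[\S 3.1]{dlS19}, \cite[\S 3.1]{dlS22}.
\item The analogous exponents were shown to be positive for all simple groups of higher rank by Liao \cite{Lia14} and by de Laat and de la Salle \cite{dLdlS15}, and for all their lattices by de la Salle \cite{dlS19}.
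\item Related work enlarges the class of Banach spaces rather than the rate of growth; see \cite{dlS16,dLMdlS16,Yao26}.
\end{itemize}

We solve this problem for every $n$ and $F$. Set
\[r_F \coloneqq \begin{dcases*}
1 & if $F = \CC$,\\
2 & if $F = \R$,\\
\infty & if $F$ is nonarchimedean.
\end{dcases*}\]

\begin{theorem}
\label{thm:exponent}
Let $n \geq 3$, and let $\epsilon_n \in \{0,1\}$ be congruent to $n$ modulo $2$. Then
\[s_n(F) = \min\left\{\frac{n}{2},\ \frac{\epsilon_n}{4} + \max_{1 \leq r \leq \min\{r_F, n/2\}} r\left(\frac{n}{2} - r\right)\right\},\]
where $r$ is an integer. The critical exponent is the same for $\PGL_n(F)$ and for every cocompact lattice in $\SL_n(F)$ or $\PGL_n(F)$.
\end{theorem}

The values are as follows.
\[\begin{array}{c|cccccc}
n & 3 & 4 & 5 & 6 & 7 & n \geq 8\\ \hline
F \neq \CC & 3/4 & 1 & 7/4 & 2 & 13/4 & n/2\\
F = \CC & 3/4 & 1 & 7/4 & 2 & 11/4 & n/2 - 1 + \epsilon_n/4
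\end{array}\]

\subsection{Kazhdan Projections for Arbitrary Length Functions}

Theorem \ref{thm:exponent} is a special case of a result that keeps track of growth in every direction. Let $G \coloneqq \PGL_n(F)$, let $A$ be its diagonal torus, and let $\af \coloneqq \{x \in \R^n : \sum_i x_i = 0\}$. For $a \in A$, we write $\log a$ for the orthogonal projection of $(\log|a_i|)_i$ to $\af$. The \emph{growth set} of a length function $\ell$ on $G$ is
\[\Omega_\ell \coloneqq \left\{\mu \in \af : \langle \mu, \log a\rangle \leq \lim_{m \to \infty} \frac{\ell(a^m)}{m} \text{ for all } a \in A\right\}.\]
It is compact, convex, and invariant under the symmetric group $S_n$. The growth set of a representation $\pi$ is that of $\max\{0,\log\|\pi(\cdot)\|\}$.

For $1 \leq k \leq n-1$ and $0 \leq r \leq \min\{k,n-k\}$, define
\[\mu_{k,r} \coloneqq \Bigl(\underbrace{\tfrac{r}{2},\ldots,\tfrac{r}{2}}_{k-r}, \underbrace{\tfrac{n-2k}{4},\ldots,\tfrac{n-2k}{4}}_{2r}, \underbrace{-\tfrac{r}{2},\ldots,-\tfrac{r}{2}}_{n-k-r}\Bigr) \in \af.\]
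Let $\Delta_k$ be the convex hull of all permutations of the vectors $\mu_{k,r}$ with $r \leq \min\{k,n-k,r_F\}$.

\begin{theorem}
\label{thm:main}
Let $\Omega \subset \af$ be nonempty, compact, convex, and $S_n$-invariant. The following are equivalent:
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item $\Cl_\ell(G)$ has a Kazhdan projection for every length function $\ell$ with $\Omega_\ell \subseteq \Omega$.
\item Every continuous affine action of $G$ on a Hilbert space whose linear part has growth set contained in $\Omega$ has a fixed point.
\item $\Omega$ contains none of the polytopes $\Delta_1,\ldots,\Delta_{n-1}$.
\end{enumerate}
\end{theorem}

For $n = 3$, condition (iii) says that $\Omega$ contains neither of the points $\pm(\frac14,\frac14,-\frac12)$.

\begin{remark}
Our counterexample at the critical exponent has growth $e^{(s_n(F) + o(1))\ell_0}$, so we do not decide whether the supremum defining $s_n(F)$ is attained. We also do not assert that $p$ is a limit of probability measures, and we do not treat nonuniform lattices.
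\end{remark}

\subsection{Comparisons between Fields and with Earlier Methods}

The proof treats all local fields together. The number $r_F$ enters because the Godement--Jacquet zeta function $\prod_{i=0}^{r-1}\zeta_F(s-i)$ has a \emph{simple} pole at $s = 0$ precisely when $r \leq r_F$.

In Section \ref{sect:reduction}, we use the Shilov idempotent theorem to show that only $n-1$ explicit characters of a Hecke algebra can obstruct the existence of $p$. This is in the spirit of the theorem of Vershik and Karpushev \cite{VK82} for unitary representations.

In Section \ref{sect:lower}, we show that the $k$-th character forces growth at least $\Delta_k$. We test it against rank one operators in the Schr\"odinger representations of a Heisenberg-type subgroup. Unipotent subgroups are the classical source of decay estimates for unitary representations \cite{How82,Oh02}, and Heisenberg subgroups underlie the Banach space fixed point theorems of \cite{Opp23,dLdlS23}. For unbounded representations, one must first conjugate such a subgroup close to the identity, which is costly for norms. We avoid this loss by estimating spectral radii.

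In Section \ref{sect:upper}, we construct affine actions with growth $\Delta_k$ on Sobolev spaces on Grassmannians. Their determinantal weights are modelled on Stein's norms on matrix space \cite{Ste67}, and the estimate of their growth borrows from the theory of transfer operators (cf.\ \cite{BT07}). The two theorems are deduced in Section \ref{sect:applications}.

\section{Preliminaries}

\subsection{Local Fields and Matrices}

Let $|\cdot|$ be the normalised absolute value of $F$, and let $K_m$ be the standard maximal compact subgroup of $\GL_m(F)$. For matrices of the same size, we write $\xi \cdot X \coloneqq \sum_{i,j}\xi_{ij}X_{ij}$, and we put $|\xi| \coloneqq \max_{i,j}|\xi_{ij}|$ and $\langle\xi\rangle \coloneqq 1 + |\xi|$.

On any matrix space, let $\Phi(X)$ be $\exp(-[F:\R]\pi\Tr X\tp{\overline{X}})$ if $F$ is archimedean, and the indicator function of the integral matrices otherwise. We fix the additive character $\psi$ and the self-dual measures so that $\Phi$ is its own Fourier transform, where $\widehat{f}(\xi) \coloneqq \int f(X)\overline{\psi}(\xi\cdot X)\,dX$. For nonarchimedean $F$, smooth means locally constant.

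For $x \in \Mat_{k \times m}(F)$ of rank $k$, the \emph{height} $H(x)$ is defined by
\[H\left(h\begin{pmatrix}1_k & 0\end{pmatrix}y\right) \coloneqq \left|\det h\right| \qquad (h \in \GL_k(F),\ y \in K_m).\]
For any matrix $\xi$, put $D(\xi) \coloneqq H\begin{pmatrix}1 & \xi\end{pmatrix}$. Up to bounded factors, $D(\xi)$ is the largest absolute value of a minor of $\xi$, the empty minor being $1$. It is also comparable to $\prod_i\max\{1,s_i\}$, where the $s_i$ are the absolute values of the singular values of $\xi$. Expanding minors gives
\begin{equation}
\label{eqn:D}
D(\xi+\xi') \ll \langle\xi'\rangle^{O(1)}D(\xi), \qquad D(g\xi g') \ll (\langle g\rangle\langle g'\rangle)^{O(1)}D(\xi)
\end{equation}
for all matrices of compatible sizes.

\subsection{Groups and Measures}

Let $K$ be the image of $K_n$ in $G$, and let $B$ be the lower triangular subgroup. Let $G^0$ be the image of $\{g : \left|\det g\right| = 1\}$; it is a normal subgroup of finite index, equal to $G$ when $F$ is archimedean. We extend $\ell_0$ to $G$ by $\ell_0(KaK) \coloneqq \max_i|(\log a)_i|$. Every length function on $G$ is $O(1+\ell_0)$.

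\begin{lemma}
\label{lem:rate}
Let $\ell$ be a length function on $G$, and let $\kappa_\ell$ be the support function of $\Omega_\ell$. Then $\kappa_\ell(\log a) = \lim_m \ell(a^m)/m$ for $a \in A$. For every $\epsilon > 0$ and $g \in KaK$,
\[\ell(g) \leq \kappa_\ell(\log a) + \epsilon\ell_0(g) + O_\epsilon(1).\]
\end{lemma}

\begin{proof}
The limit depends only on $\log a$, and it is subadditive, homogeneous, and $S_n$-invariant. It therefore extends to a sublinear function on $\af$, which is the support function of $\Omega_\ell$. Choose finitely many $a_i \in A$ with $\epsilon$-dense directions and with $\ell(a_i) \leq \kappa_\ell(\log a_i) + \epsilon\ell_0(a_i)$. Any $a \in A$ is of the form $a_i^m a'$ with $\ell_0(a') \leq O(\epsilon\ell_0(a)) + O_\epsilon(1)$. The inequality follows after rescaling $\epsilon$.
\end{proof}

A complex measure $\nu$ on $G$ is \emph{rapidly decaying} if $\int e^{N\ell_0}\,d|\nu| < \infty$ for all $N$. The norm $\|\cdot\|_\ell$ is defined on these measures, and their completion is a unital Banach algebra containing $\Cl_\ell(G)$ as an ideal. We write convolution as a product and identify $g \in G$ with its Dirac mass. We write $\check{\nu}$ for the image of $\nu$ under inversion and $\vartheta_0(\nu)$ for its total mass. Right translation of functions is denoted by $\rho$.

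\subsection{A Godement--Jacquet Integral}

Let $\zeta_F(s)$ be $\pi^{-s/2}\Gamma(s/2)$, $2(2\pi)^{-s}\Gamma(s)$, or $(1-q^{-s})^{-1}$, according as $F$ is real, complex, or has residue field of order $q$. For a suitable Haar measure and $\Re(s) > r-1$, we have \cite{GJ72}
\[\zeta_r(s) \coloneqq \int_{\GL_r(F)}\Phi(h)\left|\det h\right|^s\,dh = \prod_{i=0}^{r-1}\zeta_F(s-i).\]
For $\xi \in \GL_r(F)$, put
\[\KK_s(\xi) \coloneqq \int_{\GL_r(F)}\Phi(h)\Phi(\tp{h}^{-1}\xi)\left|\det h\right|^{s-r}\,dh.\]
This converges locally uniformly in $(s,\xi) \in \CC\times\GL_r(F)$. For real $s$, it is nonnegative everywhere and positive near $K_r$.

\begin{lemma}
\label{lem:GJ}
Regard $D$ as a function on $\Mat_{r\times r}(F)$. On $\GL_r(F)$, the Fourier transform of $D^{-s}$ is $\KK_s/\zeta_r(s)$. If $1 \leq r \leq r_F$, that of $\log D$ is a nonzero multiple of $\KK_0$.
\end{lemma}

\begin{proof}
By the definition of the height,
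\[\zeta_r(s)D(Z)^{-s} = \int_{\GL_r(F)}\Phi(h)\Phi(hZ)\left|\det h\right|^s\,dh.\]
Taking Fourier transforms proves the first claim for large $\Re(s)$. It holds for all $s$ since $D^{-s}$ is an entire family of tempered distributions. For $r \leq r_F$, the function $1/\zeta_r$ has a simple zero at $s = 0$, and we differentiate there.
\end{proof}

\section{Reduction to a Single $K$-Type}
\label{sect:reduction}

\subsection{The $K$-Type $\Sigma$}

Let $e_K$ be the Haar probability measure on $K$. We define a space $\Sigma$ of right $K$-invariant distributions of total mass zero, on which $K$ acts by left translation.
\begin{itemize}[leftmargin=*]
\item If $F$ is archimedean, $\Sigma$ consists of the distributions $Ye_K$ with $Y$ in the complexified Lie algebra of $G$. It is the complexification of the space of traceless Hermitian matrices over $F$.
\item If $F$ is nonarchimedean, let $a_0 \coloneqq \diag(\varpi,1,\ldots,1)$ with $\varpi$ a uniformiser. Then $\Sigma$ consists of the measures of total mass zero on $Ka_0K/K$, which is the projective space of dimension $n-1$ over the residue field.
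\end{itemize}
In both cases, $\Sigma$ is irreducible and self-dual. It is a space of spherical harmonics, as are the $K$-types used in newform theory \cite{Hum25}. Let $e_\Sigma$ be the corresponding central idempotent of $K$.

\begin{lemma}
\label{lem:masszero}
Let $\{\sigma_i\}$ be a basis of $\Sigma$, and let $\nu$ be a rapidly decaying measure of total mass zero supported on a coset of $G^0$. Then $\nu e_K = \sum_i\nu_i\sigma_i$ for some rapidly decaying measures $\nu_i$.
\end{lemma}

\begin{proof}
After a translation, $\nu$ is supported on $G^0$, and $\nu e_K = \int(ge_K - e_K)\,d\nu(g)$. If $F$ is archimedean, write $gK = \exp(Y)K$ with $Y$ traceless and Hermitian, so that
\[ge_K - e_K = \int_0^1\exp(tY)\,Ye_K\,dt.\]
If $F$ is nonarchimedean, the set $Ka_0^{-1}Ka_0K$ contains $K$ and the values at $\varpi$ of all coroots, so $g$ is a product of $O(1+\ell_0(g))$ of its elements. We telescope, using $g_1^{-1}g_2e_K - e_K \in g_1^{-1}\Sigma$ for $g_1,g_2 \in Ka_0K$. In either case, the coefficients of the $\sigma_i$ have total variation $O(1+\ell_0(g))$ and are supported where $\ell_0 \ll 1+\ell_0(g)$. Integrating over $g$ gives the result.
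\end{proof}

Let $\Gr_k$ be the Grassmannian of $k$-planes in the space $F^n$ of row vectors. Let $g_{[k]}$ denote the first $k$ rows of $g$; we pull functions on $\Gr_k$ back to $G$ via the span of these rows. Define
\[L_k(g) \coloneqq \log H(g_{[k]}) - \frac{k}{n}\log\left|\det g\right|.\]
This is a right $K$-invariant function on $G$. If $\nu$ has total mass zero, then $\rho(\nu)L_k$ is a function on $\Gr_k$.

\begin{lemma}
\label{lem:Sigmak}
Let $\Sigma_k \coloneqq \rho(\Sigma)L_k$. Then $\Sigma_k = \rho(e_\Sigma)C^\infty(\Gr_k) \cong \Sigma$, and
\[\rho(e_\Sigma)C^\infty(B\backslash G) = \bigoplus_{k=1}^{n-1}\Sigma_k.\]
\end{lemma}

\begin{proof}
The $K$-maps $\sigma\mapsto\rho(\sigma)L_k$ are linearly independent. To see this, take $\sigma$ to be a diagonal derivative, or a difference of two diagonal cosets, and evaluate at the identity; the restrictions of the $L_k$ to $A$ are the fundamental weights.

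The vectors in $\Sigma$ fixed by $K\cap B$ form a space of dimension $n-1$, and those fixed by the stabiliser in $K$ of a $k$-plane form a line. In the archimedean case, these are the traceless diagonal and block scalar matrices. In the nonarchimedean case, the two groups have $n$ and $2$ orbits on projective space. Frobenius reciprocity completes the proof.
\end{proof}

Let $\HH \coloneqq C_c^\infty(G)$. Let $\mathcal{R}$ be the algebra of elements of $e_\Sigma\HH e_\Sigma$ that commute with $K$. By Lemma \ref{lem:Sigmak}, $\mathcal{R}$ acts on $\Sigma_k$ by a character $\vartheta_k$.

\subsection{Construction of the Projection}

\begin{proposition}
\label{prop:reduction}
Suppose that none of $\vartheta_1,\ldots,\vartheta_{n-1}$ is continuous for $\|\cdot\|_\ell$. Then there exists $p \in \Cl_\ell(G)$ with $\vartheta_0(p) = 1$ and $gp = p$ for all $g \in G$.
\end{proposition}

\begin{proof}
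Choose $x_j \in \mathcal{R}$ with $\vartheta_j(x_j) = 1$ and $\|x_j\|_\ell \leq n^{-2}$. If $(t_j)$ is uniformly distributed in the unit polydisc, then for each $k$, the probability that $|\sum_jt_j\vartheta_k(x_j)| \leq 1/n$ is at most $n^{-2}$. Hence some $x = n\sum_jt_jx_j$ satisfies
\begin{equation}
\label{eqn:x}
\|x\|_\ell < 1, \qquad |\vartheta_k(x)| > 1 \quad (1 \leq k \leq n-1).
\end{equation}

Let $I(\chi)$ run over the unramified principal series, and let $\HH_K \coloneqq e_K\HH e_K$. The spherical transform is an isomorphism of $\HH_K$ onto the Weyl-invariant Fourier--Laplace transforms of functions in $C_c^\infty(A/(A\cap K))$; see \cite[Chapter IV, \S 7]{Hel84} and \cite{Mac71}. The functions $\chi\mapsto\Tr I(\chi)(x^i)$ are of this form, by the formula for induced characters. By Newton's identities, the characteristic polynomial of $x$ on $e_\Sigma I(\chi)$ is thus $\sum_{i=0}^Nb_i(\chi)z^{N-i}$, where $b_0 = 1$ and $b_1,\ldots,b_N \in \HH_K$. It follows that
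\begin{equation}
\label{eqn:CH}
\sum_{i=0}^Nx^{N-i}fb_i = 0 \qquad (f \in e_\Sigma\HH e_K).
\end{equation}
Indeed, the left-hand side $f_1$ annihilates every $I(\chi)$ by the Cayley--Hamilton theorem, so $f_1^*f_1 \in \HH_K$ vanishes.

Let $\mathcal{B}$ be the closure of $\HH_K$ in $\Cl_\ell(G)$, a commutative Banach algebra. For a character $\phi$ of $\mathcal{B}$, put $P_\phi(z) \coloneqq \sum_i\phi(b_i)z^{N-i}$. The roots of $P_{\vartheta_0}$ are the numbers $\vartheta_k(x)$, by Lemma \ref{lem:Sigmak}. So for $\phi$ near $\vartheta_0$, all roots of $P_\phi$ lie outside the closed unit disc.

For such $\phi$, and for $f' \in e_K\HH$ and $f \in e_\Sigma\HH e_K$, the sequence $\phi(f'x^mf)$ tends to zero by \eqref{eqn:x}. By \eqref{eqn:CH}, it satisfies the linear recurrence with characteristic polynomial $P_\phi$. It therefore vanishes identically, and so $\phi$ vanishes on $e_K\HH e_\Sigma\HH e_K$. By Lemma \ref{lem:masszero}, the spherical function of $\phi$ is constant on cosets of $G^0$, and hence is a character of the finite group $G/G^0$. Thus $\vartheta_0$ is isolated in the spectrum of $\mathcal{B}$.

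The Shilov idempotent theorem \cite[\S 3.5]{Kan09} provides an idempotent $p \in \mathcal{B}$ whose Gelfand transform is the indicator function of $\{\vartheta_0\}$. Let $\mathcal{M}$ be the closure of $e_\Sigma\HH p$. Right multiplication by $b_i - \vartheta_0(b_i)$ is quasinilpotent on $\mathcal{M}$, while left multiplication by $P_{\vartheta_0}(x)$ is invertible by \eqref{eqn:x}. The operator $f\mapsto\sum_ix^{N-i}fb_i$ on $\mathcal{M}$ is thus the sum of an invertible operator and a commuting quasinilpotent one, and so it is invertible. It is also zero by \eqref{eqn:CH}. Hence $\mathcal{M} = 0$.

Take $f \in \HH_K$ with $\vartheta_0(f) = 1$. Since $fp$ is invertible in $\mathcal{B}p$, we have $p \in fp\mathcal{B}$. For $\sigma \in \Sigma$, we have $\sigma fp \in \mathcal{M} = 0$. Lemma \ref{lem:masszero} now gives $gp = p$ for $g \in G^0$, and it remains to average over $G/G^0$.
\end{proof}

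We test the continuity of $\vartheta_k$ by means of the functional
\[\Lambda_k(\nu) \coloneqq (\rho(e_K\nu)L_k)(1) = \int_G\int_KL_k(yg)\,dy\,d\nu(g).\]

\begin{lemma}
\label{lem:Lambda}
Suppose that $\vartheta_k$ is continuous for $\|\cdot\|_\ell$. Let $T$ be a rapidly decaying measure of total mass zero supported on a coset of $G^0$. Then $\Lambda_k(T^m) \ll_T \|T^{m-2}\|_\ell$ for $m \geq 2$.
\end{lemma}

\begin{proof}
For $f \in \HH$, the trace of $\rho(e_\Sigma f)$ on $\Sigma_k$ is $(\dim\Sigma)\vartheta_k(f^\natural)$, where $f^\natural$ is the average of $e_\Sigma fe_\Sigma$ under conjugation by $K$. It is thus $O(\|f\|_\ell)$. The operators $\rho(y)$ with $y \in K$ span the endomorphisms of $\Sigma_k$. Translating $f$ by $K$, we see that $\rho(e_\Sigma f)$ has norm $O(\|f\|_\ell)$ on $\Sigma_k$. This bound extends to rapidly decaying measures by truncation and smoothing.

Lemma \ref{lem:masszero}, applied to $T$ and $\check{T}$, gives $Te_K = \sum_j\nu_j\sigma_j$ and $e_KT = \sum_i\check{\sigma}_i\nu_i'$. Consequently
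\[\Lambda_k(T^m) = \sum_{i,j}\left(\rho(\check{\sigma}_i)\,\rho(e_\Sigma\nu_i'T^{m-2}\nu_j)\,\rho(\sigma_j)L_k\right)(1),\]
and the result follows because $\rho(\sigma_j)L_k \in \Sigma_k$.
\end{proof}

\section{Heisenberg Integrals}
\label{sect:lower}

Fix $k$ and $1 \leq r \leq \min\{k,n-k,r_F\}$ with $2r < n$. Put $d \coloneqq n-2r$ and $j \coloneqq k-r$, so that $0 \leq j \leq d$. Let $U$ be the group of matrices
\[u(X,Y,Z) \coloneqq \begin{pmatrix}1_r & X & Z\\ 0 & 1_d & Y\\ 0 & 0 & 1_r\end{pmatrix},\]
with Haar measure $dX\,dY\,dZ$. We identify $b \in \GL_d(F)$ with $\diag(1_r,b,1_r) \in G$.

\subsection{Spectral Radii}

\begin{lemma}
\label{lem:transference}
There is a constant $M$, depending only on $\ell$, with the following property. Let $E$ be a Schwartz function on $U$ whose norm in the regular representation of $U$ is at most $1$. Then for $b \in \GL_d(F)$, the spectral radius of $bE$ for $\|\cdot\|_\ell$ is at most $M^2e^{\ell(b)}$.
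\end{lemma}

\begin{proof}
Let $M$ bound $e^\ell$ on a compact symmetric neighbourhood $O$ of the identity in $G$. The element $h_t \coloneqq \diag(t1_r,1_d,t^{-1}1_r)$ commutes with $b$ and conjugates $u(X,Y,Z)$ to $u(tX,tY,t^2Z)$. As the spectral radius is invariant under conjugation, it suffices to show that
\[\limsup_{t\to0}\|h_tEh_t^{-1}\|_\ell \leq M^2\|E\|_{\mathrm{reg}}.\]
For $|t| \leq 1$, the function $e^{\ell(h_tuh_t^{-1})}$ has polynomial growth in $u$, uniformly in $t$. So we may assume that $E$ has compact support.

We use the transference argument of Coifman and Weiss \cite{CW77}. Since $U$ is amenable, there is a compact set $V \subset U$ of positive measure such that $V' \coloneqq V\supp E$ has measure at most $(1+\epsilon)\operatorname{vol}V$. For small $t$, conjugation by $h_t$ maps $V\cup V'$ into $O$. Suppose that $\|\pi(g)\| \leq e^{\ell(g)}$, and put $\pi_t(u) \coloneqq \pi(h_tuh_t^{-1})$. For a vector $v$, the function $u\mapsto\pi_t(u)\pi_t(E)v$ agrees on $V$ with $\rho(E)$ applied to $u\mapsto1_{V'}(u)\pi_t(u)v$. Therefore
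\[\|\pi_t(E)v\|^2 \leq \frac{M^2}{\operatorname{vol}V}\int_V\|\pi_t(u)\pi_t(E)v\|^2\,du \leq (1+\epsilon)M^4\|E\|_{\mathrm{reg}}^2\|v\|^2.\qedhere\]
\end{proof}

For $\xi \in \GL_r(F)$, the Schr\"odinger representation of $\GL_d(F)\ltimes U$ on $L^2(\Mat_{r\times d}(F))$ is
\[\omega_\xi(u(X,Y,Z))\phi(t) \coloneqq \psi(\xi\cdot(Z+tY))\phi(t+X), \qquad \omega(b)\phi(t) \coloneqq \left|\det b\right|^{r/2}\phi(tb).\]
Given $\eta \in C_c^\infty(\GL_r(F))$ and Schwartz functions $\phi,\phi'$, define
\[E[\eta;\phi,\phi'](u) \coloneqq \int\eta(\xi)\langle\phi,\omega_\xi(u)\phi'\rangle\left|\det\xi\right|^d\,d\xi,\]
where $d\xi$ is the additive measure. This is a Schwartz function on $U$ of total mass zero. By Fourier inversion, it acts in $\omega_\xi$ as the rank one operator $\eta(\xi)\langle\cdot,\phi'\rangle\phi$. The regular representation of $U$ is a direct integral of multiples of the $\omega_\xi$, so these operators determine both the function and its norm in the regular representation.

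Let $\phi_0 \coloneqq \Phi/\|\Phi\|_2$, and set
\[T_\eta(b) \coloneqq b\,E[\eta;\omega(b)^{-1}\phi_0,\phi_0].\]
Since $b^{-1}E[\eta;\phi,\phi']b = E[\eta;\omega(b)^{-1}\phi,\omega(b)^{-1}\phi']$, composing rank one operators gives
\begin{equation}
\label{eqn:semigroup}
T_\eta(b)T_{\eta'}(b') = T_{\eta\eta'}(bb').
\end{equation}

\subsection{Evaluation of the Integral}

We represent a $j$-plane $W \subseteq F^d$ by the first $j$ rows of an element of $K_d$. This normalises the Haar measure on $W$ and gives a meaning to $H(Wb)$. Let $dW$ be the $K_d$-invariant probability measure on the set of $j$-planes.

\begin{proposition}
\label{prop:evaluation}
There are a constant $c \neq 0$ and a locally integrable function $w \geq 0$ on $\GL_r(F)$, positive near $1_r$, such that
\[\Lambda_k(T_\eta(b)) = c\left|\det b\right|^{-r/2}\int H(Wb)^r\,dW\int\eta(\xi)w(\xi)\,d\xi.\]
\end{proposition}

\begin{proof}
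For $x \in \Gr_k$ and a measure $\nu$ of total mass zero on $bU$, write $L(x;\nu) \coloneqq \int\log H(xg)\,d\nu(g)$. This does not depend on the basis of $x$, and $\Lambda_k(\nu)$ is its average over $\Gr_k$.

Let $x_W \coloneqq F^r\oplus W\oplus0 \in \Gr_k$. Its stabiliser in $U$ is $U_W = \{u(X,Y,0) : X \in W^r,\ WY = 0\}$, where $W^r$ is the space of matrices with rows in $W$. The orbits $x_WU$ are disjoint, and their union is an open $K_dU$-orbit of full measure. An element $g$ with $\left|\det g\right| = 1$ has Jacobian $(H(xg)/H(x))^{-n}$ at $x$ for the $K$-invariant measure. This measure is therefore a positive multiple of
\begin{equation}
\label{eqn:measure}
H(x_Wu)^{-n}\,du\,dW \qquad (u \in U_W\backslash U).
\end{equation}

Put $\lambda_W(\phi) \coloneqq \int_{W^r}\phi(t)\,dt$. Fourier inversion in $Y$ gives
\[\int_{U_W}\langle\phi,\omega_\xi(u)\phi'\rangle\,du = \left|\det\xi\right|^{j-d}\lambda_W(\phi)\overline{\lambda_W(\phi')}.\]
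Thus for $u_1 \in U$ and $E = E[\eta;\phi,\phi_0]$,
\begin{equation}
\label{eqn:unfold}
L(x_Wu_1;E) = \int\limits_{U_W\backslash U}\log H(x_Wu)\int\eta(\xi)\left|\det\xi\right|^j\lambda_W(\omega_\xi(u_1)\phi)\overline{\lambda_W(\omega_\xi(u)\phi_0)}\,d\xi\,du.
\end{equation}

First take $W = F^j\oplus0$. The quotient $U_W\backslash U$ has coordinates $X \in \Mat_{r\times(d-j)}(F)$, $Y \in \Mat_{j\times r}(F)$, and $Z \in \Mat_{r\times r}(F)$, in which
\[x_Wu = \begin{pmatrix}1_r & 0 & X & Z\\ 0 & 1_j & 0 & Y\end{pmatrix}, \qquad \lambda_W(\omega_\xi(u)\Phi) = \psi(\xi\cdot Z)\Phi(\xi\tp{Y})\Phi(X).\]
The inner integral in \eqref{eqn:unfold} is a Schwartz function of these coordinates. By the Iwasawa decomposition, there are $\alpha = \alpha(X)$ and $\beta = \beta(Y)$ in $\GL_r(F)$ with
\[\begin{pmatrix}1_r & X\end{pmatrix} \in \begin{pmatrix}\alpha & 0\end{pmatrix}K_{n-k}, \qquad \begin{pmatrix}1_j & Y\\ 0 & 1_r\end{pmatrix} \in \begin{pmatrix}\gamma & 0\\ * & \beta^{-1}\end{pmatrix}K_k,\]
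where $\left|\det\gamma\right| = \left|\det\beta\right|$. Row reduction then gives
\[H(x_Wu) = \left|\det\alpha\beta\right|D(\alpha^{-1}Z\beta^{-1}).\]
For $s \in \{0,n\}$, define
\[w_s(\xi) \coloneqq \iint\left|\det\alpha\beta\right|^{r-s}\KK_s(\tp{\alpha}\,\xi\,\tp{\beta})\,\Phi(\xi\tp{Y})\Phi(X)\,dX\,dY.\]
The integrand is nonnegative, and $w_s$ is positive near $1_r$. We perform the integrals over $Z$ by Lemma \ref{lem:GJ}. For nonzero constants $c_1,c_2$, this yields
\begin{align}
\label{eqn:w0}
L(x_Wu_1;E) &= c_1\int\eta(\xi)\left|\det\xi\right|^j\lambda_W(\omega_\xi(u_1)\phi)\,w_0(\xi)\,d\xi,\\
\label{eqn:wn}
\int_{U_W\backslash U}H(x_Wu)^{-n}\lambda_W(\omega_\xi(u)\phi_0)\,du &= c_2w_n(\xi).
\end{align}
The interchange of integrals in \eqref{eqn:w0} is justified by first taking $\eta \geq 0$, $u_1 = 1$, and $\phi = \phi_0$; Tonelli's theorem then shows that $w_0$ is locally integrable. The function $w_n$ is bounded because \eqref{eqn:measure} is a finite measure. Since $K_d$ fixes $\phi_0$ and preserves heights, both identities hold for every $W$.

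Finally, $x_Wu_1b$ is the plane $x_{Wb}\,b^{-1}u_1b$, and a change of variables gives
\[\lambda_{Wb}(\omega(b)^{-1}\phi) = \left|\det b\right|^{-r/2}H(Wb)^r\lambda_W(\phi).\]
Hence \eqref{eqn:w0} implies that
\[L(x_Wu_1;T_\eta(b)) = c_1\left|\det b\right|^{-r/2}H(Wb)^r\int\eta(\xi)\left|\det\xi\right|^j\lambda_W(\omega_\xi(u_1)\phi_0)\,w_0(\xi)\,d\xi.\]
Integrating against \eqref{eqn:measure} and using \eqref{eqn:wn}, we obtain the result with $w \coloneqq \left|\det\right|^jw_0w_n$.
\end{proof}

\begin{theorem}
\label{thm:lower}
If $\vartheta_k$ is continuous for $\|\cdot\|_\ell$, then $\Delta_k \subseteq \Omega_\ell$.
\end{theorem}

\begin{proof}
As $\mu_{k,r} = 0$ when $r = 0$ or $2r = n$, it suffices to consider $r$ as above. Let $\mu$ be the permutation of $\mu_{k,r}$ whose first $r$ and last $r$ entries are $(n-2k)/4$ and whose remaining entries are nonincreasing. For diagonal $b \in \GL_d(F)$,
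\[e^{\langle\mu,\log b\rangle} = \left|\det b\right|^{-r/2}|b_1\cdots b_j|^r.\]
Take $0 \leq \eta \leq 1$ with $\eta = 1$ near $1_r$, and put $T \coloneqq T_\eta(b)$. By \eqref{eqn:semigroup}, $T^m = T_{\eta^m}(b^m)$. Bounding $H(Wb^m)$ below by its first minor, we deduce from Proposition \ref{prop:evaluation} that $|\Lambda_k(T^m)| \gg e^{m\langle\mu,\log b\rangle}$. Lemmata \ref{lem:Lambda} and \ref{lem:transference} then give
\[e^{\langle\mu,\log b\rangle} \leq \lim_{m\to\infty}\|T^m\|_\ell^{1/m} \leq M^2e^{\ell(b)}.\]
Replacing $b$ by its powers, we find that $\langle\mu,x\rangle \leq \kappa_\ell(x)$ whenever the first $r$ and last $r$ coordinates of $x \in \af$ are all equal. For general $x$, averaging over permutations of these $2r$ coordinates preserves $\langle\mu,x\rangle$ and does not increase $\kappa_\ell(x)$. So $\mu \in \Omega_\ell$.
\end{proof}

\section{Sobolev Spaces on Grassmannians}
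\label{sect:upper}

\subsection{Construction of the Affine Action}

Fix $k$, and put $l \coloneqq n-k$. On any matrix space, let $\WW$ be the Hilbert space with norm
\[\|f\|^2 \coloneqq \int|\widehat{f}(\xi)|^2D(\xi)^{n/2}\,d\xi.\]
By \eqref{eqn:D}, left and right multiplication by invertible matrices act strongly continuously on $\WW$, and multiplication by a Schwartz function $\chi$ has norm $O(\int|\widehat{\chi}(\xi)|\langle\xi\rangle^{O(1)}\,d\xi)$.

For large $R$, let $\chi^R$ be obtained from $\chi$ by smoothly truncating $\widehat{\chi}$ to $|\xi| \leq R$. Every Schwartz seminorm of $\chi-\chi^R$ is $O_M(R^{-M})$ for all $M$. If $F$ is nonarchimedean, $\chi^R = \chi$ for large $R$.

\begin{lemma}
\label{lem:lift}
Let $\phi \in C_c^\infty(\GL_k(F))$ be nonzero, and let $\mathcal{X} \subset \Mat_{k\times l}(F)$ be compact. For $f \in L^2$ supported in $\mathcal{X}$, the function $f^\sharp(h,Y) \coloneqq \phi(h)f(h^{-1}Y)$ on $\Mat_{k\times n}(F)$ satisfies $\|f^\sharp\| \asymp \|f\|$.
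\end{lemma}

\begin{proof}
For a Schwartz function $\theta$ on $\Mat_{k\times k}(F)$, put
\[J_\theta(\eta,\xi) \coloneqq \int\theta(h)\widehat{f}(\tp{h}\xi)\overline{\psi}(\eta\cdot h)\,dh = \int f(X)\widehat{\theta}(\eta+\xi\tp{X})\,dX,\]
with additive measures. The Fourier transform of $f^\sharp$ is $J_\theta$ for $\theta = \phi\left|\det\right|^l$. By Plancherel's theorem in $\eta$,
\begin{equation}
\label{eqn:Plancherel}
\iint|J_\theta|^2D(\xi)^{n/2}\,d\eta\,d\xi = \int|\theta(h)|^2\left|\det h\right|^{-l}\int|\widehat{f}(\xi)|^2D(\tp{h}^{-1}\xi)^{n/2}\,d\xi\,dh.
\end{equation}
For our $\theta$, this is comparable to $\|f\|^2$. Since $D\begin{pmatrix}\eta & \xi\end{pmatrix} \gg D(\xi)$, we get $\|f^\sharp\| \gg \|f\|$.

For the converse, let $\mathcal{E}_R$ be the set of $(\eta,\xi)$ such that $|\eta+\xi\tp{X}| \leq R$ for some $X \in \mathcal{X}$. On this set, $D\begin{pmatrix}\eta & \xi\end{pmatrix} \ll R^{O(1)}D(\xi)$ by \eqref{eqn:D}. If $F$ is nonarchimedean, $J_\theta$ is supported in a fixed $\mathcal{E}_R$, and we are done. Otherwise, write $\theta = \det^m\theta_1$ for a large fixed $m$. Multiplication by a polynomial does not enlarge Fourier supports, so off $\mathcal{E}_R$ we may replace $\theta$ by $\det^m(\theta_1-\theta_1^R)$. For this function, \eqref{eqn:Plancherel} is $O_M(R^{-M}\|f\|^2)$, as the power of the determinant absorbs the singular factors. We conclude by summing over dyadic $R$.
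\end{proof}

For a $k$-element set $S \subset \{1,\ldots,n\}$, the \emph{standard chart} of $\Gr_k$ indexed by $S$ is the locus where the Pl\"ucker coordinate $p_S$ is nonzero. It is a copy of $\Mat_{k\times l}(F)$, with coordinates $X_{ij} = \pm p_{(S\setminus\{i\})\cup\{j\}}/p_S$ for $i \in S$ and $j \notin S$. Choose a smooth partition of unity $\{\chi_S\}$ subordinate to these charts, and let $\WW_k$ be the Hilbert space of functions on $\Gr_k$ with norm $(\sum_S\|\chi_Sf\|^2)^{1/2}$.

By Lemma \ref{lem:lift}, $\WW_k$ is the space of functions whose pullback to the $k\times n$ matrices of rank $k$ lies locally in $\WW$, with the corresponding topology. Consequently $G$ acts strongly continuously on $\WW_k$ by $\rho$, and smooth functions act by bounded multipliers. Moreover, $f\mapsto\chi f$ is bounded from $\WW_k$ to $\WW$ for every test function $\chi$ on a standard chart.

Let $\VV_k \subseteq \WW_k$ be the closed span of the functions $\rho(g)L_k-L_k$. Then $G$ acts continuously on the affine Hilbert space $L_k+\VV_k$. This action has no fixed point. Indeed, a fixed point would be a constant function on $G$, whereas $L_k$ is not left $B$-invariant.

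Let $\Pi_R$ be the Fourier projection in $\WW$ onto the matrices within distance $R$ of a matrix of rank at most $r_F$.

\begin{lemma}
\label{lem:rank}
Let $\chi$ be a test function on a standard chart. Then $\|(1-\Pi_R)\chi f\| \ll_M R^{-M}\|f\|$ for all $f \in \VV_k$ and all $M$.
\end{lemma}

\begin{proof}
We may assume that $F$ is archimedean and that $S = \{1,\ldots,k\}$. Translations of the chart are elements of $G$, and their norms on $\WW_k$ grow polynomially. So $\|\chi f\|$ is bounded by $\|f\|$ times a Schwartz seminorm of $\chi$, for every Schwartz function $\chi$. In particular, $f$ is a tempered distribution on the chart. It suffices to show that $\widehat{f}$ is supported on matrices of rank at most $r_F$, for then $(1-\Pi_R)\chi^Rf = 0$.

By the Iwasawa decomposition, $\rho(g)L_k-L_k$ is, up to a constant, of the form $\log D(\alpha X\beta+\gamma)-\log D(X)$ with $\alpha,\beta$ invertible. So we need only treat $\log D(X)$, which is a multiple of $\log\det(1+X\tp{\overline{X}})$.

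Let $P_X$ be the characteristic polynomial of $1+X\tp{\overline{X}}$. The sum of the logarithms of its roots is the divided difference of $P_X'(z)\log z$ at those roots. The Hermite--Genocchi formula therefore gives
\[\log\det(1+X\tp{\overline{X}}) = \frac{1}{(k-1)!}\int\left.\frac{d^{k-1}}{dz^{k-1}}\left(P_X'(z)\log z\right)\right|_{z=1+\|vX\|_2^2}\,dv,\]
where $v$ is uniformly distributed on the unit sphere of $\CC^k$. The integrand is a sum of polynomials in $X$ and $\overline{X}$ multiplied by functions of $vX$. Its Fourier transform is supported on the annihilator of $\{X : vX = 0\}$. This annihilator consists of matrices of rank at most $1$ if $F = \CC$, and of rank at most $2$ if $F = \R$.
\end{proof}

\subsection{The Growth Calculation}

\begin{theorem}
\label{thm:upper}
The growth set of the representation of $G$ on $\VV_k$ is contained in $\Delta_k$.
\end{theorem}

\begin{proof}
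Let $a \in A$, and put $\kappa \coloneqq \max_{\mu\in\Delta_k}\langle\mu,\log a\rangle \geq 0$. We must show that the spectral radius of $\rho(a)$ on $\VV_k$ is at most $e^\kappa$. By continuity of support functions, we may assume that the numbers $\prod_{i\in S}|a_i|$, for $k$-element sets $S$, are distinct. Let $\zeta$ be a point of the spectrum of maximal modulus; we may assume that $|\zeta| > 1$. There are unit vectors $f_\nu \in \VV_k$ with $(\rho(a)-\zeta)f_\nu\to0$.

\emph{Localisation to a chart.} Let $\mathcal{S}$ be the set of $x \in \Gr_k$ for which no smooth $\chi$ with $\chi(x) \neq 0$ satisfies $\chi f_\nu\to0$. This set is closed and $a$-invariant. By a partition of unity, $\chi f_\nu\to0$ whenever $\chi$ vanishes near $\mathcal{S}$; in particular, $\mathcal{S}$ is nonempty.

Among the standard charts that meet $\mathcal{S}$, choose the one for which $\prod_{i\in S}|a_i|$ is largest. In this chart, $a$ multiplies $X_{ij}$ by $c_{ij} \coloneqq a_j/a_i$. Call $(i,j)$ \emph{expanding} if $|c_{ij}| > 1$ and \emph{contracting} if $|c_{ij}| < 1$. By the choice of $S$, the expanding coordinates vanish on $\mathcal{S}$. So $a$ contracts the part of $\mathcal{S}$ in this chart towards the origin, which thus lies in $\mathcal{S}$.

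Choose a test function $\chi$, supported in $|X| \leq 1$, that equals $1$ near the image under $a$ of the set $\{|X| \leq 1 : X_{ij} = 0 \text{ for expanding } (i,j)\}$. For $m \geq 1$, the function $\chi\cdot\rho(a^m)(1-\chi)$ vanishes near $\mathcal{S}$. Let $\chi_1$ be a test function equal to $1$ on $\supp\chi$. The bounded sequence $v_\nu \coloneqq \chi f_\nu$ in $\WW$ does not tend to zero, and
\[\chi\rho(a^m)\chi_1v_\nu = \zeta^mv_\nu+o(1) \qquad (\nu\to\infty).\]

Fix an integer $N \geq 1$ and $\epsilon > 0$. Put $R \coloneqq e^{\epsilon m}$ and $Q \coloneqq \chi^R\rho(a^m)\chi_1^R$. Replacing the cutoffs by their truncations and inserting $\Pi_R$ costs $O_M(e^{O(mN)}R^{-M})$ over $N$ iterations, by Lemma \ref{lem:rank}. Taking $M$ large, we find that for all large $m$,
\begin{equation}
\label{eqn:zeta}
|\zeta|^{mN} \leq \|(\Pi_RQ)^N\Pi_R\|+1.
\end{equation}
In what follows, implied constants are independent of $m$, and those in exponents are also independent of $N$ and $\epsilon$.

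\emph{Chains of frequencies.} On the Fourier side, $Q$ has kernel
\[\int\widehat{\chi^R}(\xi'-c^m\upsilon)\,\widehat{\chi_1^R}(\upsilon-\xi)\,d\upsilon,\]
where $c^m\upsilon$ has entries $c_{ij}^m\upsilon_{ij}$. This vanishes unless
\begin{equation}
\label{eqn:step}
\xi'_{ij} = c_{ij}^m\xi_{ij}+O(R) \ \text{ (contracting)}, \qquad \xi_{ij} = c_{ij}^{-m}\xi'_{ij}+O(R) \ \text{ (expanding)}.
\end{equation}
It is bounded by the kernel $\mathcal{Q}(\xi',\xi)$ that equals $R^{O(1)}\prod_{\text{expanding}}|c_{ij}|^{-m}$ on the set \eqref{eqn:step} and zero elsewhere.

The kernel of $(\Pi_RQ)^N\Pi_R$ is an integral over chains $\xi_0,\ldots,\xi_N$ in the support of $\Pi_R$ whose consecutive terms satisfy \eqref{eqn:step}. Given such a chain, define $\xi_t^*$ to have contracting entries $c_{ij}^{mt}(\xi_0)_{ij}$ and expanding entries $c_{ij}^{m(t-N)}(\xi_N)_{ij}$. Then $\xi_{t+1}^* = c^m\xi_t^*$ and $\xi_t = \xi_t^*+O(R)$.

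Index the minors by pairs $\tau = (I,J)$ of sets of rows and columns. Let $\tau_t$ index the largest minor of $\xi_t^*$ of size at most $r_F$, with ties broken by a fixed ordering. All but at most $r_F$ singular values of $\xi_t^*$ are $O(R)$. Hence $D(\xi_t)$ and $D(\xi_t^*)$ both agree with the absolute value of this minor up to factors $R^{O(1)}$.

From one step to the next, the minor of $\xi_t^*$ indexed by $\tau$ is multiplied by $c_\tau^m$, where $c_\tau \coloneqq \prod_{j\in J}a_j/\prod_{i\in I}a_i$. So for each $\tau$, the set of $t$ with $\tau_t = \tau$ is an interval. Thus $\tau_t \neq \tau_{t+1}$ for at most $\binom{n}{k}$ values of $t$. At every other step,
\begin{equation}
\label{eqn:ratio}
D(\xi_{t+1})/D(\xi_t) \ll R^{O(1)}|c_{\tau_t}|^m.
\end{equation}

\emph{A single step.} The point $\xi_t$ lies in $E_{\tau_t}$, where $E_\tau$ is the set of matrices within $O(R)$ of a matrix $\xi^*$ whose $\tau$-minor has absolute value at least $R^{-O(1)}D(\xi^*)$. Write such a matrix as $\xi^* = \begin{psmallmatrix}\alpha & \beta\\ \gamma & \delta\end{psmallmatrix}$, with $\alpha$ the block indexed by $\tau$. The entries of $\alpha^{-1}\beta$, $\gamma\alpha^{-1}$, and $\delta-\gamma\alpha^{-1}\beta$ are, up to sign, minors divided by $\det\alpha$, so they are at most $R^{O(1)}$. The identity
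\[\gamma\alpha^{-1}\beta-\gamma'\alpha'^{-1}\beta' = \gamma\alpha^{-1}(\beta-\beta')+\gamma\alpha^{-1}(\alpha'-\alpha)\alpha'^{-1}\beta'+(\gamma-\gamma')\alpha'^{-1}\beta'\]
shows that on $E_\tau$, the lower right block is determined to within $R^{O(1)}$ by the other three blocks.

Let $\mathcal{I}_\tau$ be the set of pairs $(i,j)$ with $i \in I$ or $j \in J$. For fixed $\xi$, the set of $\xi' \in E_\tau$ satisfying \eqref{eqn:step} has volume at most $R^{O(1)}\prod|c_{ij}|^m$, the product being over the expanding pairs in $\mathcal{I}_\tau$. For fixed $\xi'$, the set of such $\xi \in E_\tau$ has volume at most $R^{O(1)}\prod|c_{ij}|^{-m}$, the product being over the contracting pairs in $\mathcal{I}_\tau$. Schur's test gives
\[\|1_{E_\tau}\mathcal{Q}1_{E_\tau}\|_{L^2\to L^2} \ll R^{O(1)}\prod_{(i,j)\in\mathcal{I}_\tau}|c_{ij}|^{-m/2}.\]
Let $r \leq r_F$ be the size of $\tau$. In the product $|c_\tau|^{n/4}\prod_{\mathcal{I}_\tau}|c_{ij}|^{-1/2}$, the exponent of $|a_i|$ is $r/2$ for $i \in S\setminus I$, is $(n-2k)/4$ for $i \in I\cup J$, and is $-r/2$ otherwise. These exponents are a permutation of $\mu_{k,r}$, so this product is at most $e^\kappa$.

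\emph{Conclusion.} Conjugating by $D^{n/4}$ turns the norm in \eqref{eqn:zeta} into an operator norm on $L^2$. We replace all kernels by their absolute values and split the chains according to the sequence $(\tau_t)$, for which there are $O_N(1)$ possibilities. By \eqref{eqn:ratio} and the preceding paragraph, each step with $\tau_t = \tau_{t+1}$ contributes at most $R^{O(1)}e^{m\kappa}$. Each of the remaining steps, of which there are at most $\binom{n}{k}$, contributes at most $R^{O(1)}e^{O(m)}$. Thus
\[|\zeta|^{mN} \ll_N R^{O(N)}e^{O(m)}e^{mN\kappa}.\]
Letting $m\to\infty$ gives $\log|\zeta| \leq \kappa+O(\epsilon)+O(1/N)$. Since $\epsilon$ and $N$ are arbitrary, the theorem follows.
\end{proof}

\section{Applications}
\label{sect:applications}

\subsection{Arbitrary Length Functions}

An affine action on a Hilbert space $V$ with linear part $\pi$ is the restriction to $V\times\{1\}$ of a representation $\pi^+$ on $V\oplus\CC$. This representation is block triangular, so it has the same growth set as $\pi$. If $\|\pi^+(g)\| \leq e^{\ell(g)}$ and $p \in \Cl_\ell$ is a Kazhdan projection, then $\pi^+(p)(0,1)$ is a fixed point of the affine action.

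\begin{proof}[Proof of Theorem \ref{thm:main}]
The observation above, with $\ell = \log\|\pi^+(\cdot)\|$, shows that (i) implies (ii). Theorem \ref{thm:upper}, applied to the action on $L_k+\VV_k$, shows that (ii) implies (iii).

Assume (iii), and let $\Omega_\ell \subseteq \Omega$. By Theorem \ref{thm:lower}, no $\vartheta_k$ with $k \geq 1$ is continuous. Proposition \ref{prop:reduction} gives a left-invariant element $p \in \Cl_\ell(G)$ of total mass $1$. The length function $\check{\ell}(g) \coloneqq \ell(g^{-1})$ has growth set $-\Omega_\ell$, and $-\Delta_k = \Delta_{n-k}$, so the same argument applies to $\check{\ell}$. By passing to contragredients, we see that inversion is an isometric anti-isomorphism from $\Cl_{\check{\ell}}(G)$ to $\Cl_\ell(G)$. We thereby obtain a right-invariant element $p' \in \Cl_\ell(G)$ of total mass $1$. Then $p = p'p = p'$ is a Kazhdan projection.
\end{proof}

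\subsection{Cocompact Subgroups}

Let $\Gamma$ be $G$, $\SL_n(F)$, or a cocompact lattice in one of these groups. The map $\Gamma\to G$ has finite kernel, and its image is closed, unimodular, and cocompact. We pull length functions back from $G$ to $\Gamma$. The first assertion below uses the induction argument of \cite{Laf08}.

\begin{proposition}
\label{prop:lattice}
If $\Omega_\ell$ contains no $\Delta_k$, then $\Cl_\ell(\Gamma)$ has a Kazhdan projection. For every $k$, the group $\Gamma$ has no fixed point in $L_k+\VV_k$.
\end{proposition}

\begin{proof}
After averaging over the finite kernel, we may assume that $\Gamma \subseteq G$. Then $G/\Gamma$ has an invariant probability measure $dx$. Averaging a $\Gamma$-fixed point over $G/\Gamma$ would give a $G$-fixed point, which proves the second assertion.

Choose a relatively compact Borel section of $G/\Gamma$, and let $\alpha : G\times G/\Gamma\to\Gamma$ be its cocycle. Then $\ell(\alpha(g,x)) \leq \ell(g)+c$ for some constant $c$. If $\pi$ is a representation of $\Gamma$ on $V$ bounded by $e^\ell$, the induced representation $\pi'$ on $L^2(G/\Gamma,V)$ is bounded by $e^{\ell+c}$. Let $\iota : V\to L^2(G/\Gamma,V)$ be the inclusion of the constant functions.

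For $f \in C_c(G)$, the pushforward $f^\Gamma$ of $f(g)\,dg\,dx$ under $\alpha$ satisfies $\pi(f^\Gamma) = \iota^*\pi'(f)\iota$. So $f\mapsto f^\Gamma$ preserves total mass and extends continuously to $\Cl_{\ell+c}(G)$, which has a Kazhdan projection $p$ by Theorem \ref{thm:main}. The $G$-invariant vectors of $\pi'$ are the constant functions with $\Gamma$-invariant values, so $p^\Gamma$ is left $\Gamma$-invariant. It lies in $\Cl_\ell(\Gamma)$, since it is unchanged by left convolution with any element of $C_c(\Gamma)$ of total mass $1$. Right invariance follows as in the proof of Theorem \ref{thm:main}.
\end{proof}

\subsection{The Critical Exponent}

\begin{proof}[Proof of Theorem \ref{thm:exponent}]
The growth set of $s\ell_0+c$ is the closed ball of radius $s$ for the norm
\[\mathcal{N}(\mu) \coloneqq \min_{t\in\R}\sum_{i=1}^n|\mu_i-t|,\]
which is dual to the supremum norm on $\af$. Put $s^* \coloneqq \min_k\max_{\mu\in\Delta_k}\mathcal{N}(\mu)$.

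If $s < s^*$, then $\Cl_{s\ell_0+c}(\Gamma)$ has a Kazhdan projection for every $c$ by Proposition \ref{prop:lattice}. Suppose that $s > s^*$, and let $k$ attain the minimum. By Theorem \ref{thm:upper} and Lemma \ref{lem:rate}, the representation $\pi^+$ attached to $L_k+\VV_k$ is bounded by $e^{s\ell_0+c}$ for some $c$. As $\Gamma$ has no fixed point in $L_k+\VV_k$, there is no Kazhdan projection for this $c$. So the critical exponent is $s^*$.

To compute $s^*$, we may restrict to $k \leq n/2$, since $\Delta_{n-k} = -\Delta_k$. The minimum defining $\mathcal{N}$ is attained at a median of the entries. If $k \leq n/2-1$, the smallest entry $-1/2$ of $\mu_{k,1}$ is a median, and so $\mathcal{N}(\mu_{k,1}) = n/2$. For $n \geq 4$, these values of $k$ therefore contribute exactly $n/2$ to the minimum, attained at $k = 1$. For the remaining value $k = \lfloor n/2\rfloor$, the median of $\mu_{k,r}$ with $r \geq 1$ is $\epsilon_n/4$, and
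\[\mathcal{N}(\mu_{k,r}) = r\left(\frac{n}{2}-r\right)+\frac{\epsilon_n}{4}.\]
This gives the stated formula for $n \geq 4$. For $n = 3$, only the last case occurs, and it gives $3/4$.
\end{proof}

\end{document}
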